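# Optimal Random Projections for Projective Clustering

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the target dimension needed for an oblivious linear map to preserve the cost of every clustering of a point set by $k\ge2$ flats of dimension $q$. For every fixed $\ell_z$ objective with $1\le z<\infty$, it is
$$\Theta\big(\varepsilon^{-2}(q+1)\,(\min\{q+1,k\}+\log k)\big),$$
independently of the number of points. For lines, this answers a question of Charikar and Waingarten. For $k$-means and $k$-median, it removes the $\log(1/\varepsilon)$ term from the theorem of Makarychev, Makarychev and Razenshteyn. We also show that $O((q+1)/\varepsilon)$ input points span a $(1+\varepsilon)$-optimal $q$-flat for every $z\in[1,\infty]$. This proves conjectures of Kerber and Raghvendra and of Woodruff and Yasuda. Finally, we find the optimal target dimension for preserving all $k$ and all $z$ at once.

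## 1. Introduction

Let $P=(p_1,\dots,p_n)$ be points in $\mathbb R^d$. A *$q$-flat* is an affine subspace of dimension at most $q$. Throughout, $r=q+1$. For a partition $\mathcal V=(V_1,\dots,V_k)$ of $[n]$, with empty parts allowed, put
$$\operatorname{cost}_z(P,\mathcal V)=\min_{q\text{-flats }F_1,\dots,F_k}\Big(\sum_{j}\sum_{i\in V_j}\operatorname{dist}(p_i,F_j)^z\Big)^{1/z},$$
with a maximum when $z=\infty$. Minimizing over $\mathcal V$ is the *projective clustering* problem. We ask when a random linear map $G:\mathbb R^d\to\mathbb R^m$ satisfies
$$(1-\varepsilon)\operatorname{cost}_z(P,\mathcal V)\le \operatorname{cost}_z(GP,\mathcal V)\le(1+\varepsilon)\operatorname{cost}_z(P,\mathcal V)\quad\text{for every }\mathcal V.\tag{1}$$
Under (1), any approximation algorithm can be run in dimension $m$, and its partition loses only a factor $1+O(\varepsilon)$ in the original space.

### Previous results

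The best bounds we know of are listed below. The rows marked "value" preserve only the optimal cost, and the others give (1).

| Setting | Previous dimension | This paper |
|---|---|---|
| General $k,q$, finite $z$ | $O(r^2\varepsilon^{-3}\log(r/\varepsilon)\log n)$ [KR] | $O(\varepsilon^{-2}r(\min\{r,k\}+\log k+z))$ |
| $z=2$ | $O(kr/\varepsilon^2)$, a consequence of [CEMMP] | $O(\varepsilon^{-2}r(\min\{r,k\}+\log k))$ |
| Centers, $q=0$ | $O(\varepsilon^{-2}(\log k+z\log\frac1\varepsilon+z^2))$ [MMR] | $O(\varepsilon^{-2}(\log k+z))$ |
| Centers, $q=0$ | $O(\varepsilon^{-2}(\log k+z\log\frac1\varepsilon))$, value [CW] | $O(\varepsilon^{-2}(\log k+z))$ |
| Lines, $q=1$ | $O(\varepsilon^{-3}(k\log\log n+z+\log\frac1\varepsilon))$, value [CW] | $O(\varepsilon^{-2}(\log k+z))$ |
| One flat, $k=1$ | $\tilde O(zr^2/\varepsilon^3)$, value [CW] | $O(zr/\varepsilon^2)$ |
| All $k$ and $z$ at once | $O(r^2\varepsilon^{-3}\log(r/\varepsilon)\log n)$ [KR] | $O(\varepsilon^{-2}r\log(en/r))$ |

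See [BBCGS] for an independent result on $k$-means, and [DK] for a recent account of the area. Charikar and Waingarten [CW] asked whether $\operatorname{poly}(k\log\log n/\varepsilon)$ dimensions give (1) for lines. They left the general case untreated because their method needs small coresets, which do not exist there [H].

### New results

Let $\psi(x)=\sqrt x+x$. Call a random linear map $G:\mathbb R^d\to\mathbb R^m$ a *JL map* if, for some constant $K$, all unit vectors $x$ and all $u>0$,
$$\Pr\big[\,\big||Gx|^2-1\big|>K\psi(u/m)\big]\le2e^{-u}.$$
Normalized Gaussian matrices, random sign matrices and random orthogonal projections are JL maps with an absolute constant $K$ [DG, V]. Below, $C$ and $c$ denote positive constants that depend at most on $K$ and may change from line to line.

**Theorem 1 (main theorem).** Let $k\ge1$, $q\ge0$, $1\le z<\infty$ and $0<\varepsilon,\delta<1/2$. Put
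$$D=r\big(\min\{r,k\}+\log k+z\big)+\log(1/\delta).$$
For every finite $P$, a JL map with $m\ge CD/\varepsilon^2$ satisfies (1) with probability at least $1-\delta$.

**Theorem 2 (all objectives at once).** Let $n\ge q+2$ and $0<\varepsilon,\delta<1/2$. A JL map with $m\ge C\varepsilon^{-2}(r\log(en/r)+\log(1/\delta))$ satisfies (1) simultaneously for all $k$ and all $z\in[1,\infty]$, with probability at least $1-\delta$.

Both bounds are optimal among all oblivious linear maps, the first for fixed $z$ and $k\ge2$. In particular, the term quadratic in $q$ is necessary.

**Theorem 3 (lower bounds).** Fix $q\ge0$, $z\in[1,\infty]$ and $0<\varepsilon<1/2$. Let $G:\mathbb R^d\to\mathbb R^m$ be a random linear map with any distribution, where $d$ is sufficiently large in terms of $q,\varepsilon$ and $k$ or $n$.

(a) Let $k\ge2$. If (1) holds with probability at least $0.9$ for each finite $P$, then $m\ge c\varepsilon^{-2}r(\min\{r,k\}+\log k)$.

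(b) Let $n\ge2r+1$. If (1) with $k=n$ holds with probability at least $0.9$ for each $n$-point $P$, then $m\ge c\varepsilon^{-2}r\log(en/r)$.

One ingredient of Theorem 1 settles a separate problem.

**Theorem 4 (spanning coresets).** For every finite $P$, every $q$-flat $F$ and every $\varepsilon>0$, there are at most $2r(1+1/\varepsilon)$ points of $P$ whose affine hull contains a $q$-flat $F'$ with
$$\operatorname{dist}(p,F')\le(1+\varepsilon)\operatorname{dist}(p,F)\qquad\text{for every }p\in P.$$
The same holds for linear subspaces and linear spans.

For spanning a $(1+\varepsilon)$-optimal flat, the previous general bound was $O(r^2\varepsilon^{-1}\log(r/\varepsilon))$ [SV]. For linear subspaces, $O(q/\varepsilon)$ was known for $z=2$ [BDM]. Woodruff and Yasuda [WY] proved $\tilde O(q/\varepsilon^2)$ for $z=1$, $\tilde O(q/\varepsilon)$ for $1<z<2$, and $\tilde O(q^{z/2}\varepsilon^{1-z})$ for $z>2$. They also proved a lower bound $\Omega(q/\varepsilon)$ for fixed $z$ and conjectured that it is tight. Kerber and Raghvendra [KR] conjectured $O(1/\varepsilon)$ for $q=0$ and asked about $O(q/\varepsilon)$ in general. Theorem 4 answers all three questions positively.

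### Method

We reduce clustering costs to weighted least-squares problems. We then write each least-squares residual as the expectation of a random vector built from few input points. The sampling distribution depends on the clustering, and hence on $G$. However, we can keep it close to one fixed distribution, so a change of measure replaces the union bound over clusterings.

Several ingredients are borrowed. Splitting each point along an optimal solution is used in [CEMMP, MMR], and Kirszbraun's theorem is used in [MMR]. Our estimator combines Maurey's empirical method with stochastic gradient steps under leverage-score sampling. The change of measure is of PAC-Bayesian type. The weights in Section 4 are those of iteratively reweighted least squares. Section 2 adapts the exchange argument for D-optimal designs [MSTX], and Section 5 uses the Cauchy–Binet identity behind volume sampling [DRVW].

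Put $Q(x,y)=\langle Gx,Gy\rangle-\langle x,y\rangle$. For a subspace $W$, let $\|Q\|_W$ be the maximum of $|Q(x,y)|$ over unit vectors $x,y\in W$. The standard $1/4$-net argument [V, Chapter 4] gives, for a JL map and fixed $W$,
$$\Pr\big[\|Q\|_W>2K\psi(u/m)\big]\le2\cdot9^{\dim W}e^{-u}.\tag{2}$$

## 2. Spanning coresets

**Lemma 5.** Let $x_1,\dots,x_n\in\mathbb R^d$, $a_1,\dots,a_n\in\mathbb R^r$ and $X\in\mathbb R^{d\times r}$. Let $s\ge2r$ be an integer. There are a set $S$ of at most $s$ indices and a matrix $Y$ such that, for every $i$:

1. $(Ya_i,a_i)$ is a linear combination of the pairs $(x_j,a_j)$ with $j\in S$;
2. $|x_i-Ya_i|^2\le(1+\gamma)|x_i-Xa_i|^2$, where $\gamma=4r/(s+1-2r)$.

*Proof.* If all $a_i$ vanish, there is nothing to prove. Otherwise we restrict to their span, so we may assume that they span $\mathbb R^r$. Put $R_i=x_i-Xa_i$, and suppose first that $|R_i|\le1$ for all $i$.

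Let $S$ be a sequence of indices, with repetitions allowed. Let $A_S$ have rows $a_j^\top$ and let $R_S$ have columns $R_j$, for $j$ in $S$. Define
$$\Gamma_S=I+R_S^\top R_S,\qquad M_S=A_S^\top\Gamma_S^{-1}A_S.$$
Choose $S$ of length $s$ to maximize $\det M_S$. The maximum is positive.

Fix $i$, and let $T$ be $S$ followed by $i$. Let $T-l$ denote $T$ with position $l$ deleted, and let $\mathbf e_l$ be the $l$-th coordinate vector. Block inversion gives
$$M_T=M_{T-l}+v_lv_l^\top,\qquad v_l=\frac{A_T^\top\Gamma_T^{-1}\mathbf e_l}{\sqrt{(\Gamma_T^{-1})_{ll}}}.$$
We have $(\Gamma_T^{-1})_{ll}\ge1/(\Gamma_T)_{ll}\ge1/2$ and $\Gamma_T\succeq I$. Hence
$$\sum_l v_lv_l^\top\preceq2A_T^\top\Gamma_T^{-2}A_T\preceq2M_T.$$
So some $l$ has $v_l^\top M_T^{-1}v_l\le2r/(s+1)$. By maximality,
$$\det M_S\ge\det M_{T-l}\ge\Big(1-\frac{2r}{s+1}\Big)\det M_T.\tag{3}$$

Put $g=R_S^\top R_i$ and $u=A_S^\top\Gamma_S^{-1}g$. For the last position,
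$$v_{s+1}=(a_i-u)/\sqrt\sigma,\qquad \sigma=1+|R_i|^2-g^\top\Gamma_S^{-1}g\le2.$$
Since $\det M_T=(1+v_{s+1}^\top M_S^{-1}v_{s+1})\det M_S$, inequality (3) gives
$$(a_i-u)^\top M_S^{-1}(a_i-u)\le\gamma.$$

Let $B=\Gamma_S^{-1}A_SM_S^{-1}$ and $Y=X+R_SB$. These do not depend on $i$. Since $A_S^\top B=I$, property 1 holds with coefficient vector $Ba_i$. Also $B^\top R_S^\top R_SB\preceq B^\top\Gamma_SB=M_S^{-1}$. Therefore
$$|x_i-Ya_i|^2=|R_i-R_SBa_i|^2\le|R_i|^2-2u^\top M_S^{-1}a_i+a_i^\top M_S^{-1}a_i\le|R_i|^2+\gamma.$$

In general, divide each pair $(x_i,a_i)$ by $\max\{|R_i|,\xi\}$, where $\xi>0$. We obtain $S_\xi$ and $Y_\xi$ with property 1 and
$$|x_i-Y_\xi a_i|^2\le|R_i|^2+\gamma\max\{|R_i|,\xi\}^2.$$
The matrices $Y_\xi$ stay bounded as $\xi\to0$. Pass to a subsequence on which $S_\xi$ is constant and $Y_\xi$ converges. ∎

*Proof of Theorem 4.* Write the projection of $p_i$ onto $F$ as $Xa_i$, where $a_i\in\mathbb R^r$ has first coordinate $1$. Apply Lemma 5 with $s=2r+\lfloor2r/\varepsilon\rfloor$, so that $\gamma\le2\varepsilon$. By property 1, each $Ya_i$ is an affine combination of the selected points. Let $F'$ be the affine hull of the points $Ya_i$, which has dimension at most $q$. For linear subspaces, omit the first coordinate and take the linear span. ∎

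## 3. A uniform estimate for weighted least squares

### 3.1 Setup

A partition of cost zero has cost zero after any linear map. So we may assume that some partition has positive cost, and rescale so that the least positive cost is $1/2$.

Fix an optimal family of $k$ flats for $P$. Let $L_1,\dots,L_k$ be their linear spans, so $\dim L_j\le r$. Write
$$p_i=b_i+e_i,$$
where $b_i$ is a nearest point on these flats. Then $\sum_i|e_i|^z\le2^{-z}$. Choose numbers $\rho_i>0$ with $\rho_i\ge|e_i|$ and $\sum_i\rho_i^z=1$, and put $\mu_i=\rho_i^z$. None of these choices depends on $G$.

A *design* is a partition $(V_1,\dots,V_k)$ together with vectors $a_i\in\mathbb R^r$ whose first coordinate is $1$. For points $x=(x_i)$ in any Euclidean space and weights $w_i>0$, define
$$N(x)=\min_{X_1,\dots,X_k}\Big(\sum_j\sum_{i\in V_j}|x_i-X_ja_i|^z\Big)^{1/z},\qquad E_w(x)=\min_{X_1,\dots,X_k}\sum_j\sum_{i\in V_j}w_i|x_i-X_ja_i|^2.$$
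The cost of a partition is the minimum of $N$ over the designs with that partition. Put $\eta=\sqrt{D/m}$. To prove Theorem 1, it suffices to show that if $\eta\le c$, then with probability at least $1-\delta$,
$$|N(GP)-N(P)|\le C\eta\,N(P)\quad\text{for every design with }N(P)\ge1/2.\tag{4}$$

Let $R_i$ be the residual vectors of the fit that attains $E_w(P)$. By the normal equations, the residual vectors for $E_w(GP)$ are $GR_i$.

Finally, let $\alpha=\min\{1,2/z\}$, and note that $2/\alpha\le D$. Define
$$\Lambda(w)=\begin{cases}\max_i w_i\rho_i^{2-z},&z\le2,\\ \|w\|_{z/(z-2)},&z>2.\end{cases}$$
Hölder's inequality gives, for all $y_i\ge0$,
$$\sum_iw_i\rho_i^2y_i^\alpha\le\Lambda(w)\Big(\sum_i\mu_iy_i\Big)^\alpha.\tag{5}$$

**Proposition 6.** Put $\eta_t=\eta\sqrt{(t+1)2^t}$. With probability at least $1-\delta$, the following holds for every integer $t\ge0$ with $\eta_t\le1$, every design, all positive weights $w$, and all $\beta\in[0,1]^n$:
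$$\sum_i\beta_iw_i\big||GR_i|^2-|R_i|^2\big|\le C\eta_t\Big(\sum_i\beta_iw_i|R_i|^2+2^{-t}E_w(P)+4^{-t}\Lambda(w)\Big).$$

The rest of this section proves the proposition. At scale $t$ we use the parameters
$$\theta=2^{-t},\qquad s=2^tr,\qquad M=k\,2^{t/\alpha},\qquad D_t=(t+1)2^tD.$$
Thus $\eta_t^2=D_t/m$.

### 3.2 The good event

Add a dummy index $0$ with $e_0=0$. Let $\bar\mu$ be the distribution on $\{0,\dots,n\}$ with $\bar\mu_0=1/2$ and $\bar\mu_i=\mu_i/2$ for $i\ge1$.

For a tuple $I\in\{0,\dots,n\}^{4s}$ and an index $i\in\{0,\dots,n\}$, let $\Delta(I,i)$ be the maximum of $\|Q\|_W$ over the subspaces
$$W=\operatorname{span}\big(e_i,\ (e_l)_{l\in I}\big)+L_{j_1}+\dots+L_{j_{9s}},\qquad j_1,\dots,j_{9s}\in[k].\tag{6}$$
There are at most $k^{9s}$ of them. Each has dimension at most
$$4s+1+r\min\{9s,k\}\le14s\min\{r,k\}.$$

Define $U(I,i)\ge0$ by $\Delta(I,i)=2K\psi(2U(I,i)/m)$. By (2) and a union bound, $\Pr_G[U(I,i)>u]\le e^{CD_t-2u}$. Hence $\mathbb E_G\,e^{U(I,i)}\le e^{CD_t}$. Put
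$$Z_i=\mathbb E_{I\sim\bar\mu^{4s}}\,e^{U(I,i)}.$$
Apply Markov's inequality to $\sum_i\bar\mu_iZ_i$, with failure probability $\delta2^{-t-1}$ at scale $t$. For a suitable constant $C_0$, with probability at least $1-\delta$, we have at every scale
$$Z_0\le e^{C_0D_t},\qquad\sum_{i\ge1}\mu_iZ_i\le e^{C_0D_t}.$$

**From now on we fix a map $G$ with this property.** All remaining randomness is auxiliary. Also fix $t$ with $\eta_t\le1$, and put $\lambda_i=\max\{1,\ D_t^{-1}\log Z_i-C_0\}$. Then
$$Z_i\le e^{(C_0+\lambda_i)D_t},\qquad\lambda_0=1,\qquad\sum_{i:\lambda_i>1}\mu_ie^{\lambda_iD_t}\le1.\tag{7}$$

### 3.3 Change of measure

Call a distribution $\nu$ on $\{0,\dots,n\}$ *admissible* if
$$\sum_{l\ge1}\nu_l\Big(\frac{\nu_l}{M\mu_l}\Big)^\alpha\le1.$$
We claim that for every admissible $\nu$ and every $i$,
$$\big(\mathbb E_{I\sim\nu^{4s}}\,\Delta(I,i)^2\big)^{1/2}\le C\lambda_i\eta_t.\tag{8}$$

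In this subsection, expectations are over $I\sim\nu^{4s}$, and $U=U(I,i)$. Let $f$ be the density of $\nu^{4s}$ with respect to $\bar\mu^{4s}$. Admissibility gives $\sum_{l\ge0}\nu_l(\nu_l/\bar\mu_l)^\alpha\le4M^\alpha$. Since $1/\alpha\le z$,
$$\mathbb E f^\alpha\le(4M^\alpha)^{4s}\le\exp\big(4\alpha s(\log k+(t+2)z)\big)\le e^{8\alpha D_t}.$$
Also $\mathbb E[e^U/f]\le Z_i$. By Cauchy–Schwarz, Jensen's inequality and (7),
$$\mathbb E\,e^{\alpha U/2}\le\big(\mathbb E(e^U/f)^\alpha\big)^{1/2}\big(\mathbb Ef^\alpha\big)^{1/2}\le\exp\Big(\frac\alpha2(C_0+8+\lambda_i)D_t\Big).$$
So $U$ exceeds $(C_0+8+\lambda_i)D_t+u$ with probability at most $e^{-\alpha u/2}$. As $2/\alpha\le D_t$, it follows that $(\mathbb EU^2)^{1/2}\le C\lambda_iD_t$. The left side of (8) is therefore at most
$$C\big(\sqrt{\lambda_i}\,\eta_t+\lambda_i\eta_t^2\big)\le C\lambda_i\eta_t.$$

### 3.4 A sparse unbiased estimator

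Fix a design, weights $w$, and a nonempty part $V$. Change coordinates in the span of $(a_i)_{i\in V}$ so that $\sum_{i\in V}w_ia_ia_i^\top=I_h$, where $1\le h\le r$. The least-squares fit on $V$ is then
$$X=\sum_{i\in V}w_ip_ia_i^\top,\qquad R_i=p_i-Xa_i.$$
Write $E_V=\sum_{i\in V}w_i|R_i|^2$. For every matrix $Y$,
$$\sum_{i\in V}w_i|(Y-X)a_i|^2=\|Y-X\|_F^2,\qquad\sum_{i\in V}w_i|p_i-Ya_i|^2=E_V+\|Y-X\|_F^2.\tag{9}$$

**Starting point.** Apply Lemma 5, with $4r$ selected indices, to the pairs $(b_i,a_i)_{i\in V}$ and the matrix $X$. This gives a matrix $Y_0$ whose range lies in a sum of $4r$ of the spaces $L_j$, and $|b_i-Y_0a_i|\le2|b_i-Xa_i|$ for all $i\in V$. Hence $|(Y_0-X)a_i|\le3(|R_i|+\rho_i)$, and
$$\|Y_0-X\|_F^2\le18\Big(E_V+\sum_{i\in V}w_i\rho_i^2\Big).\tag{10}$$

**Sampling.** For $l\in V$, put
$$\pi_l=w_l|a_l|^2/h,\qquad\kappa_l=\min\{1,(M\mu_l/\pi_l)^\alpha\}.$$
Then $\pi$ is a probability distribution on $V$. To draw a *sample*, first draw $l\sim\pi$, and then:

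- with probability $\kappa_l$, set $\tilde p=b_l+e_l/\kappa_l$ and give the sample the *label* $l$;
- otherwise, set $\tilde p=b_l$ and give the sample the label $0$.

The law $\nu$ of the label has $\nu_l=\pi_l\kappa_l$ for $l\in V$. It is admissible, because
$$\nu_l\Big(\frac{\nu_l}{M\mu_l}\Big)^\alpha\le\pi_l\kappa_l\Big(\frac{\pi_l}{M\mu_l}\Big)^\alpha\le\pi_l.$$

**Update.** Given $Y$, let $Y^+$ be $Y$ plus the average of $s$ independent copies of
$$\frac{w_l}{\pi_l}(\tilde p-Ya_l)a_l^\top.$$
Each copy has mean $X-Y$, so $\mathbb EY^+=X$. The expected squared Frobenius norm of one copy is
$$h\sum_{l\in V}w_l\Big(|p_l-Ya_l|^2+(\kappa_l^{-1}-1)|e_l|^2\Big).$$
By (9) and $h/s\le\theta$,
$$\mathbb E\|Y^+-X\|_F^2\le\theta\big(E_V+\|Y-X\|_F^2+B_V\big),\qquad B_V=\sum_{l\in V}w_l\rho_l^2\Big(\frac{\pi_l}{M\mu_l}\Big)^\alpha.$$

Let $\hat X$ be the result of two updates starting from $Y_0$. It uses $2s$ independent samples, and $\mathbb E\hat X=X$. By (10),
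$$\mathbb E\|\hat X-X\|_F^2\le20\theta E_V+2\theta B_V+18\theta^2\sum_{i\in V}w_i\rho_i^2.$$

Carry out this construction in every part, and put $v_i=\mathbb E|(\hat X-X)a_i|^2$. Summed over all parts, $\sum_l\pi_l\le k$. So (5) gives
$$\sum_VB_V\le(k/M)^\alpha\Lambda(w)=\theta\Lambda(w),\qquad\sum_iw_i\rho_i^2\le\Lambda(w).$$
Using (9) once more,
$$\sum_iw_iv_i\le20\big(\theta E_w(P)+\theta^2\Lambda(w)\big).\tag{11}$$

### 3.5 End of the proof of Proposition 6

Fix $i\in V$. Let $x=p_i-\hat Xa_i$, and let $x'$ be an independent copy of $x$. Then
$$Q(R_i,R_i)=\mathbb E\,Q(x,x'),\qquad\sigma_i^2:=\mathbb E|x|^2=|R_i|^2+v_i.$$
Let $I$ be the tuple of the $4s$ labels used by the two copies. It has law $\nu^{4s}$.

The matrix $Y_0$, the samples and $b_i$ together involve at most $4r+4s+1\le9s$ of the spaces $L_j$. So $x$, $x'$ and $e_i$ lie in a common subspace (6) for the pair $(I,i)$. Likewise, $x-e_i$ and $x'-e_i$ lie in a common subspace (6) for the pair $(I,0)$.

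If $\lambda_i=1$, then Cauchy–Schwarz, the independence of $x$ and $x'$, and (8) give
$$|Q(R_i,R_i)|\le\mathbb E\big[\Delta(I,i)\,|x|\,|x'|\big]\le\big(\mathbb E\Delta(I,i)^2\big)^{1/2}\sigma_i^2\le C\eta_t\sigma_i^2.$$

If $\lambda_i>1$, expand
$$Q(x,x')=Q(x-e_i,x'-e_i)+Q(e_i,x')+Q(x,e_i)-Q(e_i,e_i).$$
Bound the first term using $\Delta(I,0)$ and the others using $\Delta(I,i)$. The same argument gives
$$|Q(R_i,R_i)|\le C\eta_t\big((\sigma_i+\rho_i)^2+2\lambda_i\rho_i\sigma_i+\lambda_i\rho_i^2\big)\le C\eta_t\big(\sigma_i^2+\lambda_i^2\rho_i^2\big).$$

It remains to sum the extra terms. For $\lambda\ge1$ we have $\lambda^{2/\alpha}\le e^{(\lambda-1)D_t}$. By (5) and (7),
$$\sum_{i:\lambda_i>1}w_i\rho_i^2\lambda_i^2\le\Lambda(w)\Big(\sum_{i:\lambda_i>1}\mu_i\lambda_i^{2/\alpha}\Big)^\alpha\le e^{-\alpha D_t}\Lambda(w)\le\theta^2\Lambda(w).\tag{12}$$
Multiply the bounds on $|Q(R_i,R_i)|$ by $\beta_iw_i$, sum over $i$, and apply (11) and (12). ∎

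## 4. Proof of Theorem 1

We prove (4) on the event of Proposition 6. Fix a design with $N(P)\ge1/2$. Taking $t=0$ and all $\beta_i=1$ gives, for all positive weights $w$,
$$|E_w(GP)-E_w(P)|\le C\eta\big(E_w(P)+\Lambda(w)\big).\tag{13}$$

### The case $z\ge2$

For every point sequence $x$,
$$N(x)^2=\sup\{E_w(x):\ w>0,\ \Lambda(w)\le1\}.\tag{14}$$
This is immediate for $z=2$. For $z>2$, Hölder's inequality shows that the supremum is at most $N(x)^2$. For the converse, assume $N(x)>0$ and let $u_i$ be the residual lengths of a fit attaining $N(x)$. The first-order conditions for this fit are the normal equations for the weights $w_i=(u_i/N(x))^{z-2}$. These weights have $\Lambda(w)=1$ and $E_w(x)=N(x)^2$. If some of them vanish, increase them slightly and renormalize.

By (13) and (14),
$$|N(GP)^2-N(P)^2|\le C\eta\,(N(P)^2+1)\le5C\eta\,N(P)^2.$$
This implies (4).

### The case $1\le z<2$

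Here the natural weights can have unbounded $\Lambda$, so we approach them gradually. For $u\ge0$ and $\sigma>0$, Young's inequality gives
$$\tfrac2z\,u^z\le\sigma^{z-2}u^2+\big(\tfrac2z-1\big)\sigma^z.\tag{15}$$

Name the two sequences $P$ and $GP$ as $x$ and $y$, in such a way that $N(x)\le N(y)$. Put $A=N(x)^z$, and let $u_i$ be the residual lengths of a fit attaining $N(x)$. For real $\tau\ge0$, define
$$\sigma_i(\tau)=\big(u_i^z+2^{-\tau}\rho_i^z\big)^{1/z},\qquad w_i(\tau)=\sigma_i(\tau)^{z-2}.$$
Since $0<(2-z)/z\le1$, we have
$$\sum_i\sigma_i(\tau)^z=A+2^{-\tau},\qquad\Lambda(w(\tau))\le2^\tau,\qquad0\le w_i'(\tau)\le w_i(\tau).$$

Write $F_x(\tau)=E_{w(\tau)}(x)$ and $F_y(\tau)=E_{w(\tau)}(y)$. The fit with residual lengths $u_i$ shows that $F_x\le A$. Summing (15) over the least-squares residuals of $x$, and then of $y$, gives
$$A-2^{-\tau}\le F_x(\tau)\le A,\qquad F_y(\tau)\ge N(y)^z-2^{-\tau}.\tag{16}$$
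The last inequality uses $A\le N(y)^z$.

Let $T=\lceil\log_2(1/\eta)\rceil$, $H=F_{GP}-F_P$ and $H^*=\max_{[0,T]}|H|$. By (16) at $\tau=T$,
$$0\le N(y)^z-N(x)^z\le H^*+\eta.\tag{17}$$

We now bound $H^*$. The residuals $R_i(\tau)$ depend smoothly on $\tau$, and the normal equations give
$$F_P'=\sum_iw_i'|R_i|^2,\qquad F_{GP}'=\sum_iw_i'|GR_i|^2.$$
Let $t$ be an integer with $0\le t<T$, and let $\tau\in[t,t+1]$. We have $\eta_t\le\sqrt{\eta T}$, which is as small as we wish when $\eta\le c$. Proposition 6 with $\beta_i=w_i'/w_i$ gives
$$|H'|\le C\eta_t\big(F_P'+2^{-t}(F_P+2)\big).$$
Whichever of the two sequences $x$ is, we have $F_P'\le F_x'+|H'|$ and $F_P\le A+H^*$. Absorbing $|H'|$ into the left side,
$$|H'|\le C\eta_t\big(F_x'+2^{-t}(A+H^*+1)\big).$$
By (16), $\int_t^{t+1}F_x'\le2^{-t}$. By (13), $|H(0)|\le C\eta(A+H^*+1)$. Integrating,
$$H^*\le C(A+H^*+1)\sum_{t\ge0}2^{-t}\eta_t\le C\eta\,(A+H^*+1),$$
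because $\sum_t\sqrt{(t+1)2^{-t}}$ converges. For $\eta\le c$, this gives $H^*\le C\eta(A+1)$.

Finally, $A\le N(P)^z$ and $N(P)^z\ge1/4$. So (17) yields $|N(GP)^z-N(P)^z|\le C\eta\,N(P)^z$, which implies (4). Theorem 1 follows. ∎

## 5. A Kirszbraun theorem for flats

For $q=0$, the next statement is the one-point form of Kirszbraun's extension theorem.

**Theorem 7.** Let $(x_i)_{i\le n}$ and $(y_i)_{i\le n}$ be points in two Euclidean spaces. Suppose that
$$\Big|\sum_ic_iy_i\Big|\le L\Big|\sum_ic_ix_i\Big|$$
whenever $\sum_ic_i=0$ and at most $q+2$ of the $c_i$ are nonzero. Then for every $q$-flat $F$ there is a $q$-flat $F'$ with $\operatorname{dist}(y_i,F')\le L\operatorname{dist}(x_i,F)$ for all $i$.

*Proof.* Put $d_i=\operatorname{dist}(x_i,F)$. Replace $F$ by the affine hull of the projections of the $x_i$. These projections can then be written as $Xa_i$, where the $a_i$ have first coordinate $1$ and span $\mathbb R^h$, with $h\le r$. Let $A$ have rows $a_i^\top$. Define $E_w$ as before, with a single part.

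For scalar data $\xi\in\mathbb R^n$ and positive weights $w$, the Schur complement formula and the Cauchy–Binet formula give
$$E_w(\xi)\,\det\big(A^\top\operatorname{diag}(w)A\big)=\sum_{|S|=h+1}\Big(\prod_{i\in S}w_i\Big)\det[A_S\ \ \xi_S]^2.$$
Write $\det[A_S\ \ \xi_S]=\sum_{i\in S}c_i^S\xi_i$. The coefficients $c_i^S$ depend only on $A$. They sum to zero because $A$ has a column of ones.

Summing over coordinates, $E_w(x)$ is a nonnegative combination of the quantities $|\sum_ic_i^Sx_i|^2$. The same combination, applied to $y$, equals $E_w(y)$. Hence
$$E_w(y)\le L^2E_w(x)\le L^2\sum_iw_id_i^2\qquad\text{for all }w>0.\tag{18}$$

Let $\mathcal K$ be the set of $u\in\mathbb R^n$ for which some $Y$ satisfies $u_i\ge|y_i-Ya_i|^2$ for all $i$. This set is closed and convex. Suppose that it does not contain the point $(L^2d_i^2)_i$. Strict separation gives $w\ge0$ with $E_w(y)>L^2\sum_iw_id_i^2$. This inequality survives a small increase of all the weights, contradicting (18).

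So some $Y$ has $|y_i-Ya_i|\le Ld_i$ for all $i$. Let $F'$ be the affine hull of the points $Ya_i$. ∎

*Proof of Theorem 2.* For each set of $q+2$ input points, let $W$ be the span of their differences, so $\dim W\le r$. Apply (2) and take a union bound over the $\binom n{q+2}$ sets. With probability at least $1-\delta$, all these subspaces satisfy $\|Q\|_W\le\varepsilon$. Now apply Theorem 7 in both directions to each part of any partition. ∎

## 6. Proof of Theorem 3

Composing $G$ with an independent uniformly random rotation of $\mathbb R^d$ preserves the hypothesis, so assume that this has been done. Write $\mathbb R^d=W\oplus H$ orthogonally, with $\dim W=q$ and $\dim H=d'$. Let $A$ be the restriction of $G$ to $H$, followed by the orthogonal projection onto $(GW)^\perp$.

### Step 1: a cluster that measures one vector

Let $z'$ be the exponent dual to $z$. The cost of fitting one $q$-flat to $q+2$ points $x_0,\dots,x_r$ is
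$$\min\Big\{\Big|\sum_lc_lx_l\Big|:\ \sum_lc_l=0,\ \|c\|_{z'}=1\Big\}.\tag{19}$$
Indeed, the displaced points $x_l-\xi_l$ lie in a $q$-flat exactly when $\sum_lc_l\xi_l=\sum_lc_lx_l$ for some such $c$. For fixed $c$, Hölder's inequality and its equality case show that the least $\ell_z$ norm of such a displacement is $|\sum_lc_lx_l|$.

Let $v_1,\dots,v_r$ be the vertices of a simplex in $W$ with centroid $v_0=0$. Up to scaling, the only affine dependence among $v_0,\dots,v_r$ is $c^*=(-r,1,\dots,1)$. For $x,y_1,\dots,y_r\in H$, consider the cluster
$$-x/r,\quad Tv_1+y_1,\ \dots,\ Tv_r+y_r.\tag{20}$$
Put $y=\sum_ly_l$. As $T\to\infty$, the cost of this cluster tends to $|x+y|/\|c^*\|_{z'}$. If $G$ is injective on $W$, the cost of its image tends to $|A(x+y)|/\|c^*\|_{z'}$.

We check the second limit; the first is the case where $G$ is the identity. For the upper bound, use coefficients proportional to $c^*+c'/T$ in (19). Here $c'$ has sum zero and is chosen so that $\sum_lc_l'Gv_l$ cancels the component of $G(x+y)$ in $GW$. For the lower bound, the costs are bounded, so the minimizers in (19) satisfy $\sum_lc_lGv_l\to0$. They therefore approach $\pm c^*/\|c^*\|_{z'}$, and projecting onto $(GW)^\perp$ gives the bound.

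### Step 2: many vectors must be preserved

Let $f_{l,j}$ and $f'_{l,i}$ be distinct members of an orthonormal system in $H$.

In case (a), put $s=\min\{r,k-1\}$ and $J=\lfloor(k-1)/s\rfloor$. For $l\le s$, let
$$Y_l=\Big\{f_{l,j}+q^{-1/2}\sum_{i=1}^q\pm f'_{l,i}\ :\ j\le J,\ \text{all choices of signs}\Big\},$$
omitting the sum if $q=0$. For $s<l\le r$, let $Y_l=\{0\}$.

In case (b), put $J=\lfloor(n-1)/r\rfloor\ge2$ and $Y_l=\{f_{l,j}:j\le J\}$ for all $l\le r$.

In both cases, rescale the sets by a common factor so that $Y=Y_1+\dots+Y_r$ consists of unit vectors. Let $\omega=\mathbb E\max_{y\in Y}\langle g,y\rangle$, where $g$ is a standard Gaussian vector. The maximum splits over the blocks. So $\omega^2\ge cs(q+\log J)$ in case (a), and $\omega^2\ge cr\log J$ in case (b). Consequently
$$1+\omega^2\ge\begin{cases}cr(\min\{r,k\}+\log k)&\text{in case (a)},\\ cr\log(en/r)&\text{in case (b)}.\end{cases}\tag{21}$$
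To verify (a), note that $1+sq\ge r\min\{r,k\}/4$. If $k-1\le r$, then $\log k\le2\min\{r,k\}$. Otherwise $s=r$ and $\log k\le\log J+2r$.

Fix a unit vector $x\in H$ orthogonal to all the $Y_l$. Let $P_T$ consist of $-x/r$ and the sets $Tv_l+Y_l$. In case (b), pad it to $n$ points. Every cluster (20) with $y_l\in Y_l$ extends to a permitted partition whose other parts have cost zero. In case (a), the remaining points lie in $sJ\le k-1$ flats. In case (b), they can be singletons.

By Fatou's lemma, with probability at least $0.9$, property (1) holds for $P_T$ for infinitely many integers $T$. On this event, $G$ is almost surely injective on $W$. Otherwise rotation invariance would force $\operatorname{rank}G<q$, and every projected cost would vanish. Step 1 now shows that, with probability at least $0.9$,
$$(1-\varepsilon)|x+y|\le|A(x+y)|\le(1+\varepsilon)|x+y|\quad\text{for all }y\in Y.$$
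The same argument applies with $-x$ in place of $x$, and also with every $Y_l$ replaced by $\{0\}$. By polarization, with probability at least $0.7$,
$$|Ax|\ge\tfrac12\qquad\text{and}\qquad|\langle Ax,Ay\rangle|\le2\varepsilon\quad\text{for all }y\in Y.\tag{22}$$

### Step 3: the rank of $A$ must be large

Rotate $x$ and $Y$ together by a uniformly random rotation of $H$, independent of $G$. Then (22) still holds with probability at least $0.7$. Since $d$ is large, we may assume $m\le d'/20$.

Let $\Pi$ be the orthogonal projection onto the row space of $A$. With probability at least $0.9$, we have $|\Pi x|^2\le10m/d'$. Let $u$ be the component of $A^\top Ax$ orthogonal to $x$. Since $|Ax|^2=\langle A^\top Ax,\Pi x\rangle$, these two events imply
$$|u|^2=|A^\top Ax|^2-|Ax|^4\ge|Ax|^4\Big(\frac{d'}{10m}-1\Big)\ge\frac{d'}{320\,m}.$$

Conditionally on $G$ and $x$, the set $Y$ is uniformly rotated within $H\cap x^\perp$. So $\max_y|\langle Ax,Ay\rangle|=\max_y|\langle u,y\rangle|$ has the law of $|u|\max_y|\langle g,y\rangle|/|g|$, where $g$ is standard Gaussian in dimension $d'-1$. By Gaussian concentration and anticoncentration of a single coordinate, with probability at least $0.9$,
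$$|g|\le2\sqrt{d'},\qquad\max_y|\langle g,y\rangle|\ge\max\{\omega-3,\ 0.01\}\ge c(1+\omega).$$

The failure probabilities add up to at most $0.5$, so all these events can occur together. Comparing with (22) gives $2\varepsilon\ge c(1+\omega)/\sqrt m$. Theorem 3 now follows from (21). ∎

## 7. Remaining questions

Theorem 3(a) concerns the guarantee (1) for all partitions, with $k\ge2$. We have not determined whether the term $r\min\{r,k\}$ is needed to preserve only the optimal value. We also do not claim that the dependence on $z$ in Theorem 1 is optimal as $z$ grows.
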